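\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\BDiff}{BDiff}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}

\title{Homological stability for spaces of surfaces in smooth four-manifolds}
\author{Claude}
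\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the space of smooth genus $g$ surfaces in a compact $4$-manifold $M$ that are bounded by a given knot $K\subset\partial M$. Cantero and Randal-Williams proved that the corresponding spaces are homologically stable when the ambient manifold is simply connected and of dimension at least five. We settle the four-dimensional case: for simply connected $M$, stability holds if and only if some $2$-sphere in $\partial M$ meets $K$ transversally in a single point. Given such a sphere, stabilization is an isomorphism on $H_k$ for $k\le\frac13(2g-2)$. This remains true for arbitrary $\pi_1(M)$ if one restricts to $\pi_1$-trivial surfaces.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
Let $M$ be a compact, connected, smooth $4$-manifold and let $K\subset\partial M$ be an oriented knot. We write $\E_g(M,K)$ for the space of compact, connected, oriented, smooth surfaces $F\subset M$ of genus $g$, with $\partial F=K$, such that $\pi_1(F)\to\pi_1(M)$ is trivial. It carries the quotient of the $C^\infty$-topology on embeddings. Connected sum with an unknotted torus in a collar of $\partial M$ defines stabilization maps
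\begin{equation}\label{eq:system}
\E_0(M,K)\xrightarrow{\ s\ }\E_1(M,K)\xrightarrow{\ s\ }\E_2(M,K)\xrightarrow{\ s\ }\cdots.
\end{equation}
Cantero and Randal-Williams \cite[Theorem 1.3]{CRW} extended Harer's stability theorem \cite{Ha} to the analogous system in any simply connected manifold of dimension at least five. In this paper we treat dimension four, where the answer depends on the knot.

A \emph{dual sphere} for a knot or link in $\partial M$ is an embedded $2$-sphere $G\subset\partial M$ that meets it transversally in exactly one point.

\begin{theorem}\label{thm:main}
Suppose that $K$ has a dual sphere. Then
\[
s_*\colon H_k(\E_g(M,K);\Z)\longrightarrow H_k(\E_{g+1}(M,K);\Z)
\]
is an isomorphism for $k\le\frac13(2g-2)$ and an epimorphism for $k\le\frac23g$.
\end{theorem}

The range is that of \cite{CRW}, and no assumption is made on $\pi_1(M)$. For simply connected $M$ the hypothesis is also necessary.

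\begin{theorem}\label{thm:converse}
Suppose that $M$ is simply connected and that $K$ has no dual sphere. Then $s_*\colon H_0(\E_g(M,K);\Z)\to H_0(\E_{g+1}(M,K);\Z)$ fails to be surjective for all sufficiently large $g$.
\end{theorem}

Thus for simply connected $M$, the system \eqref{eq:system} is homologically stable exactly when $K$ has a dual sphere. We do not identify the stable homology here.

Theorem \ref{thm:main} also applies to closed surfaces. Suppose that a closed $4$-manifold contains a copy of $S^2\times D^2$. Surfaces that meet it in the fiber $\{z\}\times D^2$ correspond to surfaces in the exterior bounded by $\{z\}\times S^1$, and this knot has a dual sphere. This is the setting of Gabai's light bulb theorem \cite[Theorem 9.7]{Ga}, and our condition on $\pi_1(F)$ is his $G$-inessentiality. Gabai's theorem concerns path components, as do \cite{ST} and the recent papers \cite{CK,Y}, and the case $k=0$ of Theorem \ref{thm:main} overlaps with that literature. For disks, Kosanovi\'c and Teichner \cite{KT} describe the whole homotopy type of the embedding space. Stability for \emph{immersed} surfaces is due to Randal-Williams \cite{RW}. We know of no earlier stability theorem in positive degrees for smoothly embedded surfaces in a $4$-manifold.

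Konno and Lin \cite{KL} showed that diffeomorphism groups of smooth $4$-manifolds are not homologically stable under connected sum with $S^2\times S^2$. For pairs we obtain a positive result. Let $\Diff_\partial(M,F)$ be the group of diffeomorphisms that fix $\partial M$ pointwise and preserve $F$.

\begin{corollary}\label{cor:diff}
Suppose that $K$ has a dual sphere, and let $F\in\E_g(M,K)$. Then the map $\BDiff_\partial(M,F)\to\BDiff_\partial(M,s(F))$ induces an isomorphism on $H_k(-;\Z)$ for $k\le\frac13(2g-2)$ and an epimorphism for $k\le\frac23g$.
\end{corollary}

\subsection{Ideas behind the proof}
As in \cite{CRW} and \cite{GRW}, we resolve the space of surfaces by the ways of destabilizing a surface. A destabilization of $F$ is an arc in $F$ together with a thickened disk in $M$ that moves the arc into $\partial M$. We call this a \emph{box}. Boxes form a semi-simplicial space $W_\bullet(F)$, which maps to the disordered arc complex $\D(F)$ of Harr, Vistrup and Wahl \cite{HVW}. The main task is to show that $W_\bullet(F)$ is as highly connected as $\D(F)$.

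In higher dimensions, general position separates the disks from each other and from $F$. In dimension four it does not, so we do not try to lift simplices of $\D(F)$ one at a time. Instead we show that the part of $W_\bullet(F)$ over a closed simplex with $r$ vertices is about $r/2$-connected. This is enough, because cutting along $r$ arcs lowers the connectivity of $\D(F)$ by only about $r/3$.

The estimate is obtained in two steps. First, following Kosanovi\'c and Teichner \cite{KT}, who build on Cerf's half-disk trick, we attach a $3$-handle along the dual sphere. The surface acquires a free edge and can be shrunk onto a collection of arcs and bands, whose spines have codimension three. Second, we apply the multiple disjunction theorem of Goodwillie and Klein \cite{GK}. It concerns forgetting bands, whereas we need a statement about inserting standard bands, and Proposition \ref{prop:cube} converts one into the other. That proposition is a space-level analogue of the decomposition of $\mathrm{FI}\sharp$-modules \cite{CEF}, which Buryak \cite{Bu} has used to study the rational cohomology of spaces of string links.

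For Theorem \ref{thm:converse} we use acyclic groups to construct a surface whose meridian has infinite order. We then obstruct destabilization by the second homology of the group of a surface, as was done in $S^4$ by Brunner, Mayland and Simon \cite{BMS}.

\subsection{Plan of the paper}
Section \ref{sec:bands} reduces Theorem \ref{thm:main} and Corollary \ref{cor:diff} to a statement about a single band move. Section \ref{sec:complex} defines $W_\bullet(F)$. Section \ref{sec:simplex} analyzes the boxes over one simplex of $\D(F)$, and Section \ref{sec:conn} deduces high connectivity. Section \ref{sec:stab} contains the spectral sequence argument, and Section \ref{sec:converse} proves Theorem \ref{thm:converse}. The result on cubical diagrams is proved in Appendix \ref{app}.

\section{Band Moves and Stabilization}\label{sec:bands}

Manifolds may have corners, which we round when necessary. Embeddings and surfaces are transverse to the boundary of the ambient manifold. Homology is integral unless otherwise indicated, and every space is $(-2)$-connected.

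We use two standard tools freely; see \cite{Ce} and \cite[Section 2]{CRW}. By \emph{isotopy extension}, restriction maps between embedding spaces are Serre fibrations, and a $\Diff_\partial(M)$-equivariant map to a space of surfaces is a fiber bundle. By \emph{uniqueness of collars}, the space of collars on a compact codimension zero piece of the boundary is weakly contractible, and requiring surfaces to be products in such a collar does not change the weak homotopy type of the space of surfaces.

Let $L\subset\partial M$ be a non-empty oriented link, with a lift $\ell$ to the universal cover of $M$. Let $\E_g(M,L)$ be the space of compact, connected, oriented genus $g$ surfaces $F$ with $\partial F=L$ such that $\ell$ extends to a lift of $F$. For a knot this agrees with the earlier definition. If the knot has no lift, the spaces in \eqref{eq:system} are empty.

\begin{construction}\label{con:model}
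Let $\HH\subset\C$ be the closed upper half-plane, let $R=[0,1]\times[0,1]\subset\HH$, and let $\Delta\subset\C$ be the closed disk of radius $2$. Fix a smooth function $f\colon\HH\to\C$ such that:
\begin{enumerate}
\item[(i)] $f=1$ outside $[\frac14,\frac34]\times[\frac14,\infty)$;
\item[(ii)] $|f|\le1$, with equality outside $[\frac14,\frac34]^2$;
\item[(iii)] $f$ has exactly one zero, and it is non-degenerate.
\end{enumerate}
Put
\[
V=R\times\Delta,\qquad \partial_0V=[0,1]\times\Delta,\qquad P=\{(x,y)\in V\mid y^2=f(x)\}.
\]
The surface $P$ is a double cover of $R$ branched at one point. It is therefore a disk, and it meets $\partial_0V$ in the two intervals $[0,1]\times\{\pm1\}$. We regard it as a band joining them. Its \emph{core} is an arc in $P$ from $(\frac12,1)$ to $(\frac12,-1)$. We write $V+t$ and $P+t$ for the translates by $t\in\R$ in the $x$-coordinate.
\end{construction}

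\begin{definition}
An \emph{admissible chart} for $L$ is an embedding $\HH\times\C\hookrightarrow M$ that meets $\partial M$ in $\R\times\C$ and meets $L$ in $\R\times\{\pm1\}$, such that:
\begin{enumerate}
\item[(i)] the two \emph{strands} $\R\times\{\pm1\}$ are oriented in the same direction;
\item[(ii)] $\ell$ extends over the union of $L$ with the chart;
\item[(iii)] the chart is disjoint from some dual sphere of $L$.
\end{enumerate}
Let $\nu\in\{1,2\}$ be the number of components of $L$ that meet the chart. The \emph{complexity} of $\E_g(M,L)$ with respect to the chart is $n=2g+\nu-1$.
\end{definition}

Cut a surface along a non-separating arc from one strand to the other, and take as new strands the parts of the old ones to the right of the arc. If $\nu=2$, then $g$ is unchanged and $\nu$ becomes $1$. If $\nu=1$, then $g$ drops by one and $\nu$ becomes $2$. In both cases the complexity drops by one.

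For $p\ge-1$, let $Y_p\subset\E_g(M,L)$ be the subspace of surfaces that meet $V+2j$ in $P+2j$ for $0\le j\le p$, and that remain connected when these bands are removed. Thus $Y_{-1}=\E_g(M,L)$. The following is the form of Theorem \ref{thm:main} that we will prove.

\begin{theorem}\label{thm:band}
For every admissible chart, $H_k(\E_g(M,L),Y_0)=0$ whenever $3k\le n-1$.
\end{theorem}

Let $M_p$ be the closure of the complement of $\bigcup_{j\le p}(V+2j)$ in $M$. Removing these $p+1$ pieces gives a weak equivalence from $Y_p$ to a space $\E_{g_p}(M_p,L_p)$. The link $L_p$ inherits a lift and a dual sphere, and the part of the chart to the right of $V+2p$ is an admissible chart for it. Hence:
\begin{equation}\label{eq:instance}
Y_{p+1}\subset Y_p\ \text{ is an inclusion of the kind in Theorem \ref{thm:band}, of complexity }n-p-1.
\end{equation}

The function $\operatorname{Im}x$ has a single critical point on $\{y^2=f(x)\}$, and it is a saddle. So in the collar $\operatorname{Im}x\le1$ this surface is the trace of an oriented band move on the two strands. The core of that band is a straight segment between the strands. Every oriented band has a neighborhood of this form. Suppose that a band is disjoint from a dual sphere and that the lift extends over it. Then the map that glues on the trace of the band move is weakly equivalent to the inclusion $Y_0\subset\E_g(M,L)$ for a suitable admissible chart, where $L$ is the new link.

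\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:diff}, assuming Theorem \ref{thm:band}]
Choose a small ball in $\partial M$ that meets $K$ in an unknotted arc and misses the dual sphere. The map $s$ is the composite of two band moves in this ball,
\[
\E_g(M,K)\xrightarrow{\ \beta\ }\E_g(M,K\sqcup O)\xrightarrow{\ \alpha\ }\E_{g+1}(M,K).
\]
The first splits off a small unknot $O$, and the second is its reverse. The targets have complexity $2g+1$ and $2g+2$. By Theorem \ref{thm:band}, $\beta_*$ is surjective on $H_k$ for $3k\le2g$, while $\alpha_*$ is surjective for $3k\le2g+1$ and bijective for $3k\le2g-2$. Capping off $O$ with a disk is a left homotopy inverse of $\beta$, so $\beta_*$ is always injective. This proves Theorem \ref{thm:main}.

All these maps and homotopies take place in an external collar, so they are equivariant for $\Diff_\partial(M)$. By the Serre spectral sequence, the vanishing of relative homology passes to homotopy orbits, and the same argument applies to them. The path components of the homotopy orbit space of $\E_g(M,K)$ are the spaces $\BDiff_\partial(M,F)$. For $g\ge1$ stabilization is a bijection on components, so we may restrict to one of them. For $g=0$ the corollary is trivial.
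\end{proof}

\section{The Complex of Embedded Boxes}\label{sec:complex}

Fix an admissible chart and a surface $F\in\E_g(M,L)$, of complexity $n$. Put
\[
\kappa(n)=\left\lfloor\frac{n-4}{3}\right\rfloor.
\]

\begin{definition}
A \emph{box} is a pair $(t,\phi)$, where $t\in\R$ and $\phi\colon V\to M$ is an embedding such that $\phi^{-1}(\partial M)=\partial_0V$ and $\phi(x,y)=(x+t,y)$ on $\partial_0V$. Let $W_p(F)$ be the space of tuples $((t_0,\phi_0),\dots,(t_p,\phi_p))$ of boxes with disjoint images such that:
\begin{enumerate}
\item[(i)] $t_0<\dots<t_p$;
\item[(ii)] $\phi_i^{-1}(F)=P$ for each $i$;
\item[(iii)] $F\setminus\bigcup_i\phi_i(P)$ is connected.
\end{enumerate}
Omitting entries makes $W_\bullet(F)$ a semi-simplicial space.
\end{definition}

\begin{theorem}\label{thm:conn}
The space $|W_\bullet(F)|$ is $\kappa(n)$-connected.
\end{theorem}

The proof occupies the rest of this section and the next two. Let $\D(F)$ be the following simplicial complex. A vertex is an isotopy class of non-separating arcs in $F$ from one strand to the other, where the endpoints may slide along the strands. Vertices span a simplex if they have disjoint representatives, with connected complement, whose endpoints occur in the same order on both strands. Each simplex is thereby ordered. Sliding the endpoints to $(0,\pm1)$ identifies $\D(F)$ with the disordered arc complex of \cite{HVW}.

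\begin{theorem}[{\cite[Theorem C]{HVW}}]\label{thm:HVW}
For a connected oriented surface of genus $g$ with any number of boundary components, the complex $\D(F)$ is $\frac13(2g+\nu-5)$-connected. That is, it is $\kappa(n)$-connected.
\end{theorem}

\begin{lemma}\label{lem:link}
If a simplex $\sigma$ of $\D(F)$ has $r$ vertices, then $\lk(\sigma)$ is $\kappa(n-r)$-connected.
\end{lemma}

\begin{proof}
Let $\lk^+(\sigma)\subset\lk(\sigma)$ be the full subcomplex on the vertices that come after all those of $\sigma$. It is the disordered arc complex of the surface cut along $\sigma$, so it is $\kappa(n-r)$-connected.

Call the other vertices of $\lk(\sigma)$ bad, and filter $\lk(\sigma)$ by the number of bad vertices in a simplex. At the $q$-th stage, for each simplex $\rho$ consisting of $q$ bad vertices, we attach $\rho*\lk^+(\sigma\cup\rho)$ along $\partial\rho*\lk^+(\sigma\cup\rho)$. The latter complex is $(q-1+\kappa(n-r-q))$-connected, and hence $(\kappa(n-r)-1)$-connected. Since we are coning it off, the inclusion $\lk^+(\sigma)\subset\lk(\sigma)$ is $\kappa(n-r)$-connected.
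\end{proof}

Taking the cores of the bands $\phi_i(P)$ sends each point of $W_p(F)$ to a $p$-simplex of $\D(F)$. Let $W_\sigma$ be the preimage of the simplex $\sigma$. It is a union of path components, and it depends contravariantly on $\sigma$. We have
\[
|W_\bullet(F)|\simeq\hocolim_{\sigma}W_\sigma,\qquad\text{and we put}\qquad W[\sigma]=\hocolim_{\emptyset\ne\tau\subset\sigma}W_\tau .
\]

\section{The Boxes over a Simplex}\label{sec:simplex}

This section contains the four-dimensional part of the argument.

\begin{proposition}\label{prop:simplex}
If $\sigma$ has $r$ vertices, then $W[\sigma]$ is $(\lceil r/2\rceil-2)$-connected.
\end{proposition}

\subsection{Fixing the bands}
Number the vertices of $\sigma$ by $1,\dots,r$ in order. Choose numbers $t_i$ and disjoint embeddings $\psi_i\colon P\to F$ whose cores represent these vertices, with $\psi_i(x,\pm1)=(x+t_i,\pm1)$ for $x\in[0,1]$. This is possible because $F$ is oriented and the strands have the same direction. For $\tau\subset\sigma$, let $T_\tau\subset W_\tau$ be the subspace of tuples $(t_i,\phi_i)_{i\in\tau}$ with these values of $t_i$ and with $\phi_i|_P=\psi_i$.

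\begin{lemma}\label{lem:fix}
The inclusions $T_\tau\to W_\tau$ are weak equivalences, natural in $\tau$.
\end{lemma}

\begin{proof}
Restriction to $P$ maps $W_\tau$ to the space of systems of disjoint bands in $F$, with their positions on the strands, that represent $\tau$. By isotopy extension this is a fibration with fiber $T_\tau$. By Gramain's theorem \cite{Gr}, the components of the space of arcs with fixed endpoints in a compact surface are contractible. The thickenings of the arcs and their positions are contractible choices, so the base is weakly contractible.
\end{proof}

\subsection{Shrinking the surface}
Let $G$ be a dual sphere disjoint from the chart. Choose a thin neighborhood $G\times[-1,1]\subset\partial M$ that meets $L$ in a single fiber. Let $N$ be obtained from $M$ by attaching the $3$-handle $H=D^3\times[-1,1]$ along it.

The cocore of $H$ has a neighborhood $\R^3\times[-1,1]$ in $N$, disjoint from the bands and from the faces $\partial_0V+t_i$, in which $F$ appears as $[1,\infty)e_1\times[-1,1]$. Let $F^+$ be the union of $F$ with $[0,1]e_1\times[-1,1]$. The boundary of $F^+$ lies in $\partial N$, except for one \emph{free edge}, namely the cocore of $H$.

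The complement of the bands in $F^+$ is connected. We can therefore choose disjoint arcs $a_1,\dots,a_m\subset F^+$, with endpoints in $\partial N$ and missing the bands and the free edge, that cut this complement into a disk. Put
\[
C_0=(F^+\cap\partial N)\cup\bigcup_{i=1}^r\psi_i(P)\cup\bigcup_{j=1}^m a_j.
\]
For a compact set $C$ with $C_0\subset C\subset N$, let $T_\tau(C)$ be the space of tuples $(t_i,\phi_i)_{i\in\tau}$ of disjoint boxes in $N$ such that $\phi_i|_P=\psi_i$ and $\phi_i^{-1}(C)=P$. Then $T_\tau=T_\tau(F\cup H)$.

\begin{lemma}\label{lem:shrink}
The inclusions $T_\tau(F\cup H)\subset T_\tau(F^+)\subset T_\tau(C_0)$ are weak equivalences.
\end{lemma}

\begin{proof}
We use the following criterion for compact sets $C'\subset C$. Suppose that $h_u$, $u\ge0$, is an isotopy of $N$ that starts at the identity and fixes the bands and the faces $\partial_0V+t_i$ pointwise, with $h_u(C')=C'$ and $h_u(C)\subset C$. Suppose also that each compact subset of $T_\tau(C')$ lies in $T_\tau(h_u(C))$ for some $u$. Then $T_\tau(C)\subset T_\tau(C')$ is a weak equivalence. Indeed, the homotopy $\phi\mapsto h_u^{-1}\circ\phi$ preserves both spaces and moves any compact subset of the larger into the smaller.

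For the first inclusion, let $h_u$ shrink $H$ radially toward its cocore. This can be done preserving $F^+$. A compact family of boxes that misses the cocore also misses $h_u(H)$ for large $u$.

For the second inclusion, note that $\Sigma=F^+\setminus C_0$ is an open disk together with the interior of the free edge. So $\Sigma$ is a copy of $\R\times[0,\infty)$, embedded as a closed subset of $\Int(N)\setminus C_0$. Extend the unit vertical vector field on $\Sigma$ to $\Int(N)\setminus C_0$. Multiply it by a positive function that decays so rapidly that the product extends smoothly by zero to $N$. The resulting flow $h_u$ fixes $\partial N\cup C_0$ and maps $\Sigma$ into itself. Any compact subset of $\Sigma$ is disjoint from $h_u(\Sigma)$ for large $u$.

It remains to see that a compact family of boxes in $T_\tau(C_0)$ meets $\Sigma$ only within a compact subset of $\Sigma$. The box $\phi_i$ meets $C_0$ only in $\psi_i(P)$. Since $P$ is transverse to the faces of $V$, the surface $F^+$ leaves $\phi_i(V)$ transversally along the edges of this band. Thus $\phi_i^{-1}(F^+)$ coincides with $P$ in a neighborhood of $P$, and the neighborhood can be chosen uniformly over a compact family. So the intersections with $\Sigma$ stay away from $C_0$, as required.
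\end{proof}

\subsection{Multiple disjunction}
Let $Z=N\setminus\bigcup_j a_j$. Put $V_0=V$, $V_1=P$ and $V_2=\emptyset$. For $\epsilon\in\{0<1<2\}^r$, let $U(\epsilon)$ be the space of embeddings $\bigsqcup_iV_{\epsilon_i}\to Z$ satisfying two conditions:
\begin{enumerate}
\item[(a)] the $i$-th piece meets $\partial Z$ exactly in $V_{\epsilon_i}\cap\partial_0V$, where it is translation by $t_i$;
\item[(b)] if $\epsilon_i=1$, the core of the $i$-th band is homotopic in $Z$, relative to its endpoints, to the segment $\{t_i+\frac12\}\times[-1,1]$.
\end{enumerate}
The restriction of a box to $P$ satisfies (b), since $V$ is contractible. So restriction makes $U$ a functor, and all its maps are fibrations. We choose a point of $U(0,\dots,0)$ to make it a functor to pointed spaces.

The tuple $\psi=(\psi_i)$ lies in $U(1,\dots,1)$. Indeed, $\ell$ extends both over $F$ and over the chart, so (b) holds in $M$, and $\pi_1(M)\cong\pi_1(N)\cong\pi_1(Z)$.

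We need the following case of the theorem of Goodwillie and Klein.

\begin{theorem}[{\cite[Theorem B]{GK}}]\label{thm:GK}
Let $Z$ be a smooth $4$-manifold. Let $Q_1,\dots,Q_q$, with $q\ge2$, be compact manifold triads of handle dimension one relative to faces $\partial_0Q_i$ that are disjointly embedded in $\partial Z$. Then the $q$-cube of spaces $\Emb(\bigsqcup_{i\in S}Q_i,Z)$ of embeddings fixed on these faces, with its restriction maps, is $(q-1)$-cartesian. In particular its total homotopy fibers are $(q-2)$-connected.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop:simplex}]
We check the hypotheses of Proposition \ref{prop:cube} for $U$. A box is a collar on $\partial_0V+t_i$. So the map that forgets a box has weakly contractible fibers, which is hypothesis (i).

For (ii), let $S\subset\{1,\dots,r\}$ be non-empty and consider the total homotopy fiber $\Phi_S$ defined there. If $|S|=1$, it is the space of single bands satisfying (a) and (b). Homotopic arcs in a $4$-manifold are isotopic. The thickenings of an arc to a band with prescribed ends form a space equivalent to $\Omega S^2$, which is connected. Hence $\Phi_S$ is connected.

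If $|S|\ge2$, condition (b) does not affect $\Phi_S$, because a point of the total homotopy fiber includes a path from each band to the corresponding base band. Theorem \ref{thm:GK} shows that $\Phi_S$ is $(|S|-2)$-connected, and $|S|-2\ge\lceil|S|/2\rceil-1$.

For $\tau\subset\sigma$, write $U_\tau=U(\epsilon)$, where $\epsilon_i=0$ for $i\in\tau$ and $\epsilon_i=1$ otherwise. By Proposition \ref{prop:cube}, the map
\[
\hocolim_{\emptyset\ne\tau\subset\sigma}U_\tau\longrightarrow U_\emptyset=U(1,\dots,1)
\]
is $(\lceil r/2\rceil-1)$-connected. The fiber of the fibration $U_\tau\to U_\emptyset$ over $\psi$ is $T_\tau(C_0)$. Homotopy colimits commute with taking homotopy fibers over a fixed base, so $\hocolim_\tau T_\tau(C_0)$ is $(\lceil r/2\rceil-2)$-connected. By Lemmas \ref{lem:fix} and \ref{lem:shrink}, this space is weakly equivalent to $W[\sigma]$.
\end{proof}

\section{High Connectivity of $W_\bullet(F)$}\label{sec:conn}

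We assemble the local estimates using a form of Quillen's fiber theorem \cite{Qu}. The proof below is the mapping cylinder argument of \cite{Ba}.

\begin{lemma}\label{lem:quillen}
If the join $W[\sigma]*\lk(\sigma)$ is $m$-connected for every simplex $\sigma$, then the map $\hocolim_\sigma W_\sigma\to|\D(F)|$ is $(m+1)$-connected.
\end{lemma}

\begin{proof}
Replace each $W_\sigma$, naturally in $\sigma$, by a poset $Q_\sigma$ of the same weak homotopy type. For example, one may subdivide its singular complex twice. Let $\mathcal P$ be the poset of simplices of $\D(F)$. Let $\mathcal Q$ be the poset of pairs $(\sigma,x)$ with $x\in Q_\sigma$, where $(\tau,y)\le(\sigma,x)$ if $\tau\subset\sigma$ and $y\le x|_\tau$. Let $\pi\colon\mathcal Q\to\mathcal P$ be the projection. By \cite{Th}, $\mathcal Q$ models the homotopy colimit, and $\pi^{-1}(\mathcal P_{\le\sigma})$ models $W[\sigma]$.

Order $\mathcal Q\sqcup\mathcal P$ by adding the relations $z<\sigma$ whenever $\pi(z)\le\sigma$. This poset deformation retracts to $\mathcal P$. Build it from $\mathcal Q$ by adding the elements of $\mathcal P$ in order of decreasing dimension, which is possible because $\D(F)$ is finite-dimensional. Adding $\sigma$ cones off $\pi^{-1}(\mathcal P_{\le\sigma})*\mathcal P_{>\sigma}\simeq W[\sigma]*\lk(\sigma)$. Each step is therefore $(m+1)$-connected.
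\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conn}]
Let $\sigma$ have $r$ vertices. By Proposition \ref{prop:simplex} and Lemma \ref{lem:link}, the connectivity of $W[\sigma]*\lk(\sigma)$ is at least
\[
(\lceil r/2\rceil-2)+\kappa(n-r)+2\ \ge\ \lceil r/3\rceil+\kappa(n-r)\ \ge\ \kappa(n).
\]
By Lemma \ref{lem:quillen}, the map $|W_\bullet(F)|\to|\D(F)|$ is $(\kappa(n)+1)$-connected. Its target is $\kappa(n)$-connected by Theorem \ref{thm:HVW}.
\end{proof}

\section{Homological Stability}\label{sec:stab}

\subsection{A semi-simplicial resolution}
Let $X_p$ be the space of pairs $(F,w)$ with $F\in\E_g(M,L)$ and $w\in W_p(F)$, and let $X_{-1}=\E_g(M,L)$. The augmentation $|X_\bullet|\to X_{-1}$ is equivariant for $\Diff_\partial(M)$, or more precisely for its identity component. It is thus a fiber bundle with fibers $|W_\bullet(F)|$, and by Theorem \ref{thm:conn} it is $(\kappa(n)+1)$-connected.

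We regard $Y_p$ as a subspace of $X_p$ by using the standard boxes $V+2j$, for $0\le j\le p$.

\begin{proposition}\label{prop:faces}
\begin{enumerate}
\item[(i)] The inclusion $Y_p\subset X_p$ is a weak equivalence.
\item[(ii)] Under these equivalences, every face map $d_i\colon X_p\to X_{p-1}$ induces the same map on homology as the inclusion $Y_p\subset Y_{p-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Forgetting the surface is a fibration from $X_p$ to the space of tuples of disjoint boxes with $t_0<\dots<t_p$. This space is weakly contractible by uniqueness of collars, and $Y_p$ is a fiber. This proves (i). Since $d_p$ restricts to the inclusion $Y_p\subset Y_{p-1}$, it remains to compare $d_i$ with $d_p$.

Put $\Omega=[-1,2p+2]\times[0,2]\subset\HH$ and $f_p(x)=\prod_{j=0}^pf(x-2j)$. Let $Y'_p\subset Y_p$ consist of the surfaces that agree with $\{y^2=f_p(x)\}$ in $\Omega\times\Delta$. The closure of the complement of the standard boxes in $\Omega\times\Delta$ is a collar on part of $\partial M_p$. There $f_p$ has modulus one and admits a square root, so $\{y^2=f_p(x)\}$ is a product in this collar. Hence $Y'_p\subset Y_p$ is a weak equivalence.

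Let $\mathcal Y$ be the space of tuples $(h,e_1,\dots,e_p)$ of the following kind.
\begin{itemize}
\item The $e_j\colon R\to\Omega$ are disjoint embeddings. Each is a real translation on the bottom edge of $R$ and otherwise misses $\partial\Omega$. Their bottom edges are in increasing order.
\item The smooth function $h\colon\Omega\to\{|z|<4\}$ agrees with $f_p$ near $\partial\Omega$ and satisfies $h\circ e_j=f$ for all $j$. It has exactly one zero outside the images of the $e_j$, and this zero is non-degenerate.
\end{itemize}
For $0\le i\le p$, let $y_i\in\mathcal Y$ be given by $h=f_p$ and the standard squares other than the $i$-th.

We claim that $\mathcal Y$ is path connected. By isotopy extension it suffices to join two points with the same $e_j$. Their functions $h,h'$ differ only on the complement of the squares, which is a disk. Each has one zero there, and the two zeros have the same sign because the boundary values agree. After an isotopy of this disk and a local deformation, $h$ and $h'$ agree near their common zero. Then $h'/h=e^v$ for a smooth function $v$ that vanishes on the squares and near $\partial\Omega$. The functions $he^{uv}$, for $u\in[0,1]$, give the required path.

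A point of $\mathcal Y$ modifies a surface in $Y'_p$ as follows: replace its part in $\Omega\times\Delta$ by $\{y^2=h(x)\}$, and equip the result with the boxes $e_j\times\mathrm{id}_\Delta$. At $y_i$ this construction is $d_i$. Along a path in $\mathcal Y$ the surface and its boxes change by an isotopy, so the result always lies in $X_{p-1}$. A path from $y_i$ to $y_p$ therefore gives a homotopy from $d_i|_{Y'_p}$ to $d_p|_{Y'_p}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:band}}
We use induction on $n$, for all $M$, $L$ and admissible charts at once. The statement is vacuous for $n\le0$. By \eqref{eq:instance} and the inductive hypothesis,
\begin{equation}\label{eq:ind}
H_q(Y_p,Y_{p+1})=0\qquad\text{for }p\ge0\text{ and }3q\le n-p-2.
\end{equation}

The augmented semi-simplicial space $X_\bullet$ has a spectral sequence
\[
E^1_{p,q}=H_q(X_p)\cong H_q(Y_p)\ \Longrightarrow\ H_{p+q+1}(X_{-1},|X_\bullet|),\qquad p\ge-1.
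\]
The abutment vanishes for $p+q\le\kappa(n)$. By Proposition \ref{prop:faces}, the differential $d^1\colon E^1_{p,q}\to E^1_{p-1,q}$ is induced by $Y_p\subset Y_{p-1}$ for even $p$, and it is zero for odd $p$.

For odd $p\ge1$, the group $E^2_{p,q}$ is thus a subgroup of $H_q(Y_p,Y_{p+1})$, so by \eqref{eq:ind} it vanishes if $3q\le n-p-2$. For even $p\ge2$, it is a quotient of $H_{q+1}(Y_{p-1},Y_p)$, so it vanishes if $3q\le n-p-4$. In both cases
\[
E^2_{p,q}=0\qquad\text{for }p\ge1\text{ and }3(p+q)\le n-1.
\]
The last inequality is equivalent to $p+q\le\kappa(n)+1$. So the groups $E^2_{-1,q}$ and $E^2_{0,q}$ of total degree at most $\kappa(n)$ receive no further differentials. They support none either, and hence they vanish.

These groups are the cokernel and the kernel of $H_q(Y_0)\to H_q(\E_g(M,L))$. That map is therefore surjective for $q\le\kappa(n)+1$ and injective for $q\le\kappa(n)$. Equivalently, $H_k(\E_g(M,L),Y_0)=0$ for $3k\le n-1$. \qed

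\section{Knots without a Dual Sphere}\label{sec:converse}

In this section $M$ is simply connected, and hence orientable, and $K$ has no dual sphere. We write $\pi_F=\pi_1(M\setminus F)$. We use three facts from group theory:
\begin{itemize}
\item every abelian group is the center of an acyclic group \cite[Theorem 7.1]{BDH};
\item every group embeds in a simple acyclic group (embed alternately in acyclic groups \cite{BDH} and in simple groups, and take the union);
\item every finitely generated group embeds in a finitely generated simple group \cite{Hall}.
\end{itemize}

\begin{proposition}\label{prop:meridian}
The knot $K$ bounds a connected oriented surface $F\subset M$ whose meridian has infinite order in $\pi_F$.
\end{proposition}

\begin{proof}
\emph{Step 1: the meridian in the boundary.}
Let $E$ be the exterior of $K$ in its component of $\partial M$, and let $\mu\in\pi_1(E)$ be the meridian. Suppose that $\mu$ has finite order. By the loop theorem, some essential simple closed curve $\gamma\subset\partial E$ bounds an embedded disk in $E$. The kernel of $H_1(\partial E;\mathbb Q)\to H_1(E;\mathbb Q)$ is one-dimensional and contains the primitive classes $\gamma$ and $\mu$. So $\gamma=\pm\mu$, and adding a meridian disk produces a dual sphere. This contradiction shows that $\mu$ has infinite order.

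\emph{Step 2: a model for $K(\Z,2)$.}
Let $A$ be the image of $\pi_1(\partial E)$ in $\pi_1(E)$. Choose an acyclic group $C$ with center $A$, and a simple acyclic group $\Pi$ containing $\pi_1(E)*_AC$. Put $Q=C/\langle\mu\rangle$. The central extension $\Z\to C\to Q$ realizes $BC$ as a principal circle bundle over $BQ$. Let $\xi$ be the associated disk bundle, and form the homotopy pushout
\[
J=\xi\cup_{BC}B\Pi.
\]
Since $\Pi$ is simple, $\pi_1(J)=\Pi/\langle\!\langle\mu\rangle\!\rangle$ is trivial. Since $C$ and $\Pi$ are acyclic, the zero section $BQ\to J$ is a homology equivalence. The Euler class $BQ\to K(\Z,2)$ is also a homology equivalence, because its homotopy fiber is $BC$. The Thom class of $\xi$ restricts to the Euler class, so it defines a homotopy equivalence $J\simeq K(\Z,2)$.

\emph{Step 3: a possibly disconnected surface.}
Represent the image in $C$ of a longitude of $K$ by a loop in $BC$. Acting on this loop by the circle gives a bundle map from the tubular neighborhood $K\times D^2$ to $\xi$. On $\partial E$ this map induces the given homomorphism $\pi_1(\partial E)\to C$. It therefore extends to a map $E\to B\Pi$. Sending the other components of $\partial M$ to a point of $B\Pi$, we obtain a map $\partial M\to J$.

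This map classifies the Poincar\'e dual of $K$. It extends over $M$, since $H^3(M,\partial M)\cong H_1(M)=0$. Make the extension transverse to the zero section of $\xi$, relative to $\partial M$. The preimage of the zero section is a compact oriented surface $F$ with $\partial F=K$. The complement of $F$ maps to $J\setminus BQ\simeq B\Pi$. So there is a homomorphism $\rho\colon\pi_F\to\Pi$ that sends every positively oriented meridian to a conjugate of $\mu$.

\emph{Step 4: making the surface connected.}
Some finitely generated subgroup of $\Pi$ contains $\mu$, the image of $\rho$, and a conjugating element for each component of $F$. Embed this subgroup in a finitely generated simple group $\Gamma$, and regard $\rho$ as a map to $\Gamma$. The group $\Gamma$ is generated by finitely many conjugates of $\mu$. Add to $F$ a split trivial link of $2$-spheres and send their meridians to these conjugates. Now $\rho$ is surjective.

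An arc joining two components of $F$ determines meridians $\mu_1,\mu_2$ of these components, and their images under $\rho$ are conjugate. Since $\rho$ is surjective, we can change the arc by a loop so that $\rho(\mu_1)=\rho(\mu_2)$. Adding an oriented tube along the arc changes $\pi_F$ by the single relation $\mu_1=\mu_2$, so $\rho$ descends to the new group. After finitely many such steps $F$ is connected, and its meridian maps to a conjugate of $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:converse}]
For $F\in\E_g(M,K)$, put $b(F)=\dim H_2(\pi_F;\mathbb F_2)$. By Hopf's theorem and the Thom isomorphism,
\[
b(F)\le\dim H_2(M\setminus F;\mathbb F_2)\le\dim H_2(M;\mathbb F_2)+2g.
\]
Let $m(g)$ be the maximum of $b(F)$ over the surfaces $F\in\E_g(M,K)$ whose meridian has infinite order. Stabilization changes neither the group nor the meridian. So by Proposition \ref{prop:meridian}, $m(g)$ is defined for all large $g$.

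By \cite{BMS}, there is a smooth torus $T\subset S^4$ whose group $\pi_T$ has $H_2(\pi_T;\Z)\cong\Z/2$. If the meridian of $F$ has infinite order, then $\pi_{F\#T}$ is the amalgamated product $\pi_F*_\Z\pi_T$ along the meridians. The meridian of $F\#T$ again has infinite order, and the Mayer--Vietoris sequence gives $b(F\#T)\ge b(F)+1$. Hence $m(g+1)>m(g)$. A surface that attains $m(g+1)$ is therefore not isotopic to a stabilization of a surface of genus $g$.
\end{proof}

\appendix
\section{Cubical Diagrams with Retractions}\label{app}

Let $U$ be a functor from the poset $\{0<1<2\}^r$ to pointed spaces. For $S\subset\{1,\dots,r\}$, consider the cube obtained by letting $\epsilon_i$ range over $\{1<2\}$ for $i\in S$ and setting $\epsilon_i=2$ for $i\notin S$. Let $\Phi_S$ be its total homotopy fiber over the base point.

\begin{proposition}\label{prop:cube}
Suppose that:
\begin{enumerate}
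\item[(i)] every map in $U$ that changes a single coordinate from $0$ to $2$ is a weak equivalence;
\item[(ii)] $U(2,\dots,2)$ is a point, and $\Phi_S$ is $(\lceil|S|/2\rceil-1)$-connected for all $S\ne\emptyset$.
\end{enumerate}
Then the map
\[
\hocolim_{\epsilon\in\{0,1\}^r\setminus\{(1,\dots,1)\}}U(\epsilon)\longrightarrow U(1,\dots,1)
\]
is $(\lceil r/2\rceil-1)$-connected.
\end{proposition}

We identify $\epsilon\in\{0,1\}^r$ with the set $T=\{i\mid\epsilon_i=1\}$. A \emph{cube} will mean a covariant functor from these sets to spaces. Let $I_S$ be the cube whose value at $T$ is a point if $S\subset T$ and is empty otherwise. Call a cube \emph{light} if it is weakly equivalent to a cube built by attaching cells $D^k\times I_S$, along $\partial D^k\times I_S$, with $|S|\le2k$.

\begin{lemma}\label{lem:extension}
Let $B'\to B\to B''$ be a homotopy fiber sequence of pointed cubes. If $B'$ and $B''$ are light and objectwise path connected, then so is $B$.
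\end{lemma}

\begin{proof}
Path connectedness is clear. We may assume that $B''$ is built from cells as above and that $B\to B''$ is an objectwise fibration. Filter $B$ by the preimages of the stages of $B''$.

Attaching a cell $D^k\times I_S$ to the base changes the preimage by a homotopy pushout along $\partial D^k\times\Psi\subset D^k\times\Psi$. Here $\Psi_T$ is the fiber of $B_T\to B''_T$ over the center of the cell if $S\subset T$, and is empty otherwise. A path in $B''_S$ from that center to the base point gives a weak equivalence of cubes $\Psi\simeq I_S\times B'$.

We have $I_S\times I_{S'}=I_{S\cup S'}$. So the homotopy pushout amounts to attaching one cell $D^{k+k'}\times I_{S\cup S'}$ for each cell $D^{k'}\times I_{S'}$ of $B'$. These cells satisfy $|S\cup S'|\le2(k+k')$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cube}]
For $0\le j\le r$ and $S\subset\{1,\dots,j\}$ we define functors $U^{j,S}$ on $\{0<1<2\}^r$, starting with $U^{0,\emptyset}=U$. Given $U^{j-1,S}$, let $U^{j,S}$ be obtained from it by replacing the $j$-th coordinate of the argument by $2$. Let $U^{j,S\cup\{j\}}$ be the homotopy fiber of the natural map $U^{j-1,S}\to U^{j,S}$. All these functors satisfy (i).

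By construction, $U^{r,S}$ does not depend on the coordinates outside $S$. It is weakly contractible when some coordinate in $S$ equals $2$, and hence, by (i), also when some coordinate in $S$ equals $0$. When all coordinates in $S$ equal $1$, its value is $\Phi_S$. So its restriction to $\{0,1\}^r$ is weakly equivalent to the cube with value $\Phi_S$ at the sets $T\supset S$ and a point elsewhere.

By (ii), this cube can be built from one cell $D^0\times I_\emptyset$ and cells $D^k\times I_S$ with $k\ge\lceil|S|/2\rceil$. It is therefore light and objectwise path connected. Applying Lemma \ref{lem:extension} by downward induction on $j$, we find that the restriction of $U$ to $\{0,1\}^r$ is light.

Replace this restriction by a cube built from cells. The homotopy colimit over the proper subsets of $\{1,\dots,r\}$ is then the union, in the terminal space, of the cells $D^k\times I_S$ with $S\ne\{1,\dots,r\}$. Every remaining cell has dimension at least $\lceil r/2\rceil$, which proves the proposition.
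\end{proof}

\end{document}
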